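\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\brho}{\bar{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sw}{Sw}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The equation $x^9+y^{10}=z^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $x^9+y^{10}=z^p$ has no solution in coprime nonzero integers
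when $p$ is a sufficiently large prime congruent to $1$ modulo $12$. This
appears to be the first unconditional resolution of a generalized Fermat
equation with two fixed coprime exponents for infinitely many prime values of
the third. For the other large primes, we reduce the problem to Serre's
uniformity question. The proof plays a Frey elliptic curve against a Frey
curve of genus two, and uses Serre's modularity conjecture modulo $5$ in
place of a computation of Hilbert newforms.
\end{abstract}

\maketitle

%-------------------------------------------
\section{Introduction}
%-------------------------------------------

For fixed positive integers $a,b,c$ with $1/a+1/b+1/c<1$, the
\emph{generalized Fermat equation}
\begin{equation}\label{GFE}
x^a+y^b=z^c,\qquad \gcd(x,y,z)=1,\quad xyz\neq 0,
\end{equation}
has finitely many integer solutions, by a theorem of Darmon and Granville
\cite{DG}. The Tijdeman--Zagier (or Beal) conjecture predicts that it has
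none when $\min\{a,b,c\}\geq 3$.

Since the work of Wiles \cite{Wiles}, equation \eqref{GFE} has been solved
for a number of infinite families of signatures $(a,b,c)$ involving a varying
prime $p$. Examples are $(p,p,2)$ and $(p,p,3)$ \cite{DM}, $(2,4,p)$
\cite{Ellenberg} and, for a set of $p$ of positive density, $(3,3,p)$
\cite{Kraus,Freitas}. A fuller list is given in \cite{BCDY}. In each of these
families, two of the exponents have a common factor.

Much less is known for signatures $(a,b,p)$ with $a,b\geq 2$ coprime. Some
individual cases have been treated, for instance in \cite{PSS} and
\cite{Chocian}. For signature $(2,3,p)$, Freitas, Naskr\k{e}cki and Stoll
\cite{FNS}, building on \cite{PSS}, attach each solution to one of seven
elliptic curves. Five of these curves have no complex multiplication (CM),
and three of the five survive their local tests for every $p$. Darmon's
program \cite{Darmon} provides Frey abelian varieties for other signatures.
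It has been pursued for the exponents $3,5,p$ by Pacetti and Villagra
Torcomian \cite{PV}; see also \cite{FourFive} for the exponents $4,5,p$. Here
the trivial solutions give rise to CM forms, whose elimination for all large
$p$ rests on Darmon's open large image conjecture. We know of no coprime pair
$a,b\geq 2$ for which \eqref{GFE} has been solved unconditionally for
infinitely many primes $c=p$. Our main result supplies such pairs.

\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $p_0$ such that, if
$p>p_0$ is a prime with $p\equiv 1\pmod{12}$, then the equation
$$
x^9+y^{10}=z^p
$$
has no solution in coprime nonzero integers. The same holds for
$x^{3m}+y^{10}=z^p$, for every $m\geq 2$.
\end{theorem}

An $m$-th power with $m\geq 2$ is never congruent to $2$ modulo $4$. So
Theorem~\ref{thm:main} follows from the next, more precise, statement.

\begin{theorem}\label{thm:precise}
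Let $p>p_0$ be prime, and let $x,y,z$ be coprime nonzero integers with
\begin{equation}\label{eq:main}
x^3+y^{10}=z^p,\qquad x\not\equiv 2\pmod 4 .
\end{equation}
Then either $x$ is odd and $p\equiv 3\pmod 4$, or $4\mid x$ and
$p\equiv 2\pmod 3$. In both cases, the elliptic curve $Y^2=X^3+3xX-2y^5$ has
no CM, and the image of its mod $p$ representation lies in the normalizer of
a non-split Cartan subgroup.
\end{theorem}

In particular, a positive answer to Serre's uniformity question \cite{Serre}
would remove the congruence condition from Theorem~\ref{thm:main}.

We use the multi-Frey approach of Bugeaud, Mignotte and Siksek \cite{BMS},
viewing \eqref{eq:main} as an equation of signature $(2,3,p)$ and also as one
of signature $(3,5,p)$. The second signature gives an abelian surface $J$,
which we use only to discard the five non-CM curves. The CM cases are then
treated on the elliptic curve, where the theorem of Bilu, Parent and
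Rebolledo \cite{BPR} is available.

The $\sqrt5$-torsion of $J$ is a twist of the $5$-torsion of an elliptic
curve $F/\QQ$. Congruences of this kind are due to Darmon \cite{Darmon}; see
\cite{BCDF,Modularity,Legendre} for later developments. We show that the
descent to $\QQ$ modulo $\sqrt5$ survives level lowering modulo $p$. This
reduces the elimination of Hilbert newforms to an inspection of the classical
newforms of level dividing $27$ and weight at most $6$. Apart from these
forms, the only numerical data we need are a few point counts over $\FF_7$
and $\FF_{11}$.

%-------------------------------------------
\section{Preliminaries}
%-------------------------------------------

Throughout, $x,y,z$ are coprime nonzero integers satisfying \eqref{eq:main},
and $p$ is \emph{large}, meaning that it exceeds an effectively computable
absolute constant. We have $|z|>1$, since the only integer points on
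$Y^2=X^3\pm1$ with $XY\neq0$ are $(2,\pm3)$.

Put $K=\QQ(\sqrt5)$ and $\varphi=(1+\sqrt5)/2$. Let $\sigma$ be the
nontrivial automorphism of $K$, and $\varepsilon$ the mod $5$ cyclotomic
character. The primes $2,3,7$ are inert in $K$, and $11$ splits. We write
$\Sw$ for the Swan conductor at $3$ of a representation of $G_\QQ$ or $G_K$.
It is unchanged by restriction from $G_\QQ$ to $G_K$, by quadratic twists,
and by reduction modulo a prime not dividing $3$.

We attach two elliptic curves to our solution:
\begin{align*}
E&:\ Y^2=X^3+3xX-2y^5, & \Delta_E&=-1728z^p,\\
F&:\ Y^2+3xXY+z^pY=X^3, & \Delta_F&=-27y^{10}z^{3p}.
\end{align*}
Since $j(E)=1728x^3/z^p$ is not an integer, $E$ has no CM. The point $(0,0)$
has order $3$ on $F$. From $c_4(F)=9x(9x^3-8z^p)$, we see that $F$ has
multiplicative reduction at every prime $q\neq3$ dividing $yz$.

\begin{lemma}\label{lem:two}
The Galois modules $E[2]$ and $F[2]$ are isomorphic.
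\end{lemma}

\begin{proof}
Let $\xi$ be a root of $X^3+3xX-2y^5$, and put $w=y^5/\xi-x$. Then
$2w^3+3xw^2=z^p$. Hence $\eta=-w^2$ is a root of the $2$-division polynomial
$4X^3+(3xX+z^p)^2$ of $F$. The map $\xi\mapsto\eta$ is Galois equivariant,
and it is injective because $w=-(3x\eta+z^p)/(2\eta)$.
\end{proof}

\begin{lemma}\label{lem:five}
The restriction of $\brho_{F,5}$ to $G_{\QQ(\zeta_5)}$ is absolutely
irreducible.
\end{lemma}

\begin{proof}
The curve $F$ is semistable at $5$, and no elliptic curve over $\QQ$ with a
rational $15$-isogeny has this property \cite[Chapter 5]{Wiles}. So
$\brho_{F,5}$ is irreducible, and absolutely so since it is odd. If the lemma
failed, $\brho_{F,5}$ would be induced from a character of $G_K$. The
projective image of inertia at $5$ would then be cyclic and generated by the
image of an element outside $G_K$, hence of order $2$. But for a curve
semistable at $5$, this image contains an element of order $4$ or $6$
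\cite[\S1]{Serre}.
\end{proof}

For $p>163$, the module $E[p]$ is irreducible \cite{Mazur}, and so the
following result of \cite[\S2]{FNS} applies.

\begin{proposition}[Freitas, Naskr\k{e}cki and Stoll]\label{prop:FNS}
The module $E[p]$ is isomorphic to a twist of $E'[p]$ by some
$d\in\{\pm1,\pm2,\pm3,\pm6\}$, where $E'$ is one of the curves in
Table~\ref{tab:curves}.
\end{proposition}

\begin{table}[ht]
\begin{tabular}{|c|l|c|c|}
\hline
$E'$ & model & $a_7(E')$ & CM field\\
\hline
27a1 & $Y^2+Y=X^3-7$ & $-1$ & $\QQ(\sqrt{-3})$\\
54a1 & $Y^2+XY=X^3-X^2+12X+8$ & $-1$ & none\\
96a1 & $Y^2=X^3+X^2-2X$ & $-4$ & none\\
288a1 & $Y^2=X^3+3X$ & $0$ & $\QQ(i)$\\
864a1 & $Y^2=X^3-3X+6$ & $-3$ & none\\
864b1 & $Y^2=X^3-24X+48$ & $-3$ & none\\
864c1 & $Y^2=X^3+24X-16$ & $1$ & none\\
\hline
\end{tabular}
\medskip
\caption{The seven curves. For 96a1, we also have $a_{11}=4$.}
\label{tab:curves}
\end{table}

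None of these conductors is divisible by $3^4$. Using Lemma~\ref{lem:two},
we obtain
\begin{equation}\label{eq:swan}
\Sw F[5]=\Sw F[2]=\Sw E[2]=\Sw E[p]=\Sw E'[p]\leq1 .
\end{equation}

%-------------------------------------------
\section{A curve of genus two}
%-------------------------------------------

For parameters $A,B$, put $C=A^5+B^3$ and consider the curve
$$
H_{A,B}:\ Y^2+(X^3-A)Y=A^2-2AX^3-3BX .
$$
Completing the square gives the sextic
\begin{equation}\label{eq:sextic}
X^6-10AX^3-12BX+5A^2 .
\end{equation}
This is a form of the classical Jacobian sextic, and $H_{A,B}$ is a model of
the Frey curve for the exponents $3,5,p$ (compare \cite{Darmon,PV}). We prove
the properties that we need. Write $J_{A,B}$ for the Jacobian.

\begin{lemma}\label{lem:reduction}
Let $R$ be a discrete valuation ring, with valuation $v$, in which $15$ is a
unit. Let $A,B\in R$, at least one of them a unit, and suppose that $C\neq0$.
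If $v(C)=0$, then $J_{A,B}$ has good reduction. If $v(C)>0$, then $J_{A,B}$
has purely toric reduction, and its monodromy pairing is $v(C)$ times a
perfect pairing.
\end{lemma}

\begin{proof}
For a unit $\mu$, the map $(X,Y)\mapsto(\mu X,\mu^3Y)$ is an isomorphism
\begin{equation}\label{eq:scale}
H_{A,B}\longrightarrow H_{\mu^3A,\,\mu^5B}.
\end{equation}
Accordingly, the discriminant of \eqref{eq:sextic} has weight $30$, so it is
a quadratic form in $A^5$ and $B^3$. The coefficients of $A^{10}$ and $B^6$
both equal $2^{12}3^65^5$. The form vanishes at $(A,B)=(-1,1)$, where
\eqref{eq:sextic} becomes
\begin{equation}\label{eq:nodal}
(X^2+X-1)^2(X^2-2X+5).
\end{equation}
It therefore equals $2^{12}3^65^5C^2$, and the model $H_{A,B}$ has
discriminant $3^65^5C^2$. This proves the first claim.

Suppose that $v(C)>0$, so that $A$ and $B$ are units. After an unramified
extension, we can use \eqref{eq:scale} to arrange that $A=-1$ and
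$v(B-1)=v(C)$. The special fibre is then $H_{-1,1}$. It is irreducible, and
its only singularities are two nodes, above the roots of $X^2+X-1$. Away from
characteristic $2$ this follows from \eqref{eq:nodal}, where the quadratics
have discriminants $5$ and $-16$ and resultant $45$. In characteristic $2$,
the fibre is $Y^2+(X^3+1)Y=X+1$. Its singular points are the $(\omega,\omega)$
with $\omega^2+\omega+1=0$, and the mixed partial derivative is nonzero
there. It is irreducible because it is smooth and ramified above $X=1$.

The two nodes persist on $H_{-1,1}$ over $R$, and the derivative of the
equation with respect to $B$ is a unit at each of them. So both nodes of
$H_{-1,B}$ have thickness $v(B-1)$. The dual graph consists of two loops of
length $v(C)$, and the second claim follows from \cite[Expos\'e IX]{SGA}.
\end{proof}

Let $F_{A,B}$ be the curve $Y^2+3BXY+CY=X^3$. Let $\OO=\ZZ[\varphi]$,
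regarded as a ring of coefficients, and let $\fr=\sqrt5\,\OO$.

\begin{proposition}\label{prop:RM}
There is a character $\psi:G_K\to\{\pm1\}$, unramified at the primes not
dividing $15$, with the following property. For all $A,B\in K$ with
$ABC\neq0$, the surface $J=J_{A,B}$ has multiplication by $\OO$ over $K$, the
resulting two-dimensional representations $\rho_{J,\lambda}$ have cyclotomic
determinant, and
$$
\brho_{J,\fr}\cong\psi\otimes\brho_{F_{A,B},5}
$$
as representations of $G_K$.
\end{proposition}

\begin{proof}
Put $t=-A^5/B^3$. Taking $\mu=-A^3/B^2$ in \eqref{eq:scale} identifies
$H_{A,B}$ with $H_t=H_{-t^2,t^3}$. Likewise $F_{A,B}$ is isomorphic to
$$
F_t:\ Y^2+3XY+(1-t)Y=X^3 .
$$
Both families are smooth over $U=\PP^1\setminus\{0,1,\infty\}$. Let
$\alpha,\beta,\gamma$ be local monodromies of $L=H_1(H_t,\ZZ)$ at
$0,1,\infty$, chosen so that $\alpha\beta\gamma=1$.

On the cover $t=-A^5$, the family becomes $H_{A,1}$ and is smooth at $A=0$.
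Thus $\alpha$ is induced by the automorphism \eqref{eq:scale} of $H_{0,1}$,
for some $\mu$ of order $5$. Call this automorphism $\iota_\mu$. Its
eigenvalues on holomorphic differentials are $\mu^{-1}$ and $\mu^{-2}$, so
$\alpha$ is annihilated by the fifth cyclotomic polynomial. The same argument
with $H_{-1,B}$, $t=B^{-3}$ and $\mu$ of order $3$ gives
$\gamma^2+\gamma+1=0$. Lemma~\ref{lem:reduction} gives $\beta=1+N$ with
$N^2=0$.

Put $\theta=\alpha+\alpha^{-1}$, so that $\theta^2+\theta=1$, and put
$\delta=1+2\gamma$, so that $\delta^2=-3$. Then
$$
\theta=(-1-\gamma)(1-N)+(1+N)\gamma=-1+\tfrac12(\delta N+N\delta).
$$
Since $\delta^2$ and $N^2$ are scalars, $\theta$ commutes with $\delta$ and
$N$. It is therefore an endomorphism of the local system $L$. On the fibre
$H_{0,1}$ of the cover, it is induced by $\iota_\mu+\iota_\mu^{-1}$ and so
respects the Hodge structure. By \cite[(4.1.3), (4.4.3)]{Deligne}, $\theta$
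is an endomorphism of the relative Jacobian. Specialization at $A=0$ is
injective and Galois equivariant on endomorphisms, and
$\iota_\mu+\iota_\mu^{-1}$ is fixed by $G_K$ and by the Rosati involution.
Hence so is $\theta$. This gives the action of $\OO\cong\ZZ[\theta]$ over
$K$, and the Weil pairing gives the determinant.

On $L/\fr L\cong\FF_5^2$, the elements $\alpha$ and $\beta$ are unipotent and
$\gamma$ has order $3$. So $\alpha$ and $\beta$ have no common fixed vector,
and in a suitable basis
$$
\alpha=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\beta=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad
2+c=\tr\gamma^{-1}=-1 .
$$
These matrices generate $\SL_2(\FF_5)$. The same description applies to
$F_t[5]$, because $F_t$ has fibres of types $\mathrm{I}_1$, $\mathrm{I}_3$
and $\mathrm{IV}^*$ at $0$, $1$ and $\infty$. Our two representations of
$\pi_1(U_K)$ are thus isomorphic and absolutely irreducible on the geometric
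fundamental group. By Schur's lemma they differ by a character $\psi$ of
$G_K$, and comparing determinants gives $\psi^2=1$. Finally, take
$t=\varphi^{-1}$. Then $t$ and $1-t$ are units, so both fibres have good
reduction away from $15$, and $\psi$ is unramified there.
\end{proof}

%-------------------------------------------
\section{Representations modulo $5$}
%-------------------------------------------

The next result takes the place of a computation of Hilbert newforms.

\begin{proposition}\label{prop:mod5}
Let $\rho:G_K\to\GL_2(\overline{\FF}_5)$ be a continuous semisimple
representation with determinant $\varepsilon$, unramified at the primes not
dividing $15$. Suppose that
$$
\rho^\sigma\cong\rho,\qquad \Sw\rho\leq1,\qquad \tr\rho(\Frob_{(2)})=0 .
$$
Then $\tr\rho(\Frob_{(7)})=0$, and $\tr\rho(\Frob_v)=\pm2$ for $v\mid11$.
\end{proposition}

\begin{proof}
Suppose first that $\rho=\chi\oplus\varepsilon\chi^{-1}$. Then
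$\Sw\rho=2\Sw\chi$, so $\chi$ is tame at $3$. It is tame at $\sqrt5$ because
its order is prime to $5$. Hence $\chi^2$ factors through the ray class group
of modulus $3\sqrt5$, with no infinite places. This group is
$$
(\FF_9^\times\times\FF_5^\times)/\langle-1,\varphi\rangle .
$$
We have $\varphi^4\equiv-1\pmod 3$ and $\varphi^4\equiv1\pmod{\sqrt5}$. So
the units have image of order $16$, and the ray class group has order $2$.
The ray class field is therefore $\QQ(\zeta_{15})^+$, in which $(2)$ is
inert. The hypothesis at $(2)$ says that $\chi^2(\Frob_{(2)})=-4=1$, and it
follows that $\chi^2=1$. Thus $\tr\rho(\Frob_v)=\pm(1+Nv)$ for all
$v\nmid15$, which gives the result.

Suppose now that $\rho$ is irreducible. As $\rho^\sigma\cong\rho$, it extends
to $G_\QQ$. The extension is odd and unramified outside $15$. Its conductor
exponent at $3$ is at most $2+\Sw\rho\leq3$, and its determinant is
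$\varepsilon$ or $\varepsilon^3$. By Serre's conjecture, proved by Khare and
Wintenberger \cite{KW}, together with \cite[Theorem 3.4]{Edixhoven}, some
twist of it by a power of $\varepsilon$ arises from a newform $h$ of level
dividing $27$ and weight $2\leq k\leq6$. The character of $h$ is trivial
modulo $5$ and has order dividing $18$. So it is trivial, and $k$ is even.

Since $\varepsilon(G_K)=\{\pm1\}$, the traces of $\rho$ agree up to sign with
those attached to $h$. The hypothesis at $(2)$ becomes
\begin{equation}\label{eq:a2}
a_2(h)^2\equiv2^k
\end{equation}
modulo a prime above $5$. Table~\ref{tab:forms} lists all the newforms in
question (see \cite{LMFDB}).

\begin{table}[ht]
\begin{tabular}{|c|c|c|l|c|}
\hline
$k$ & level & number of forms & $a_2(h)$ & $2^k \bmod 5$\\
\hline
$2$ & $27$ & $1$ & $0$ & $4$\\
$4$ & $9$ & $1$ & $0$ & $1$\\
$4$ & $27$ & $4$ & $\pm3,\ \pm3\sqrt2$ & $1$\\
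$6$ & $3$ & $1$ & $-6$ & $4$\\
$6$ & $9$ & $1$ & $6$ & $4$\\
$6$ & $27$ & $7$ & $0,\ \pm3\sqrt6,\ (\pm9\pm3\sqrt{17})/2$ & $4$\\
\hline
\end{tabular}
\medskip
\caption{Newforms with trivial character, of level dividing $27$ and weight
at most $6$.}
\label{tab:forms}
\end{table}

Condition \eqref{eq:a2} forces $a_2(h)$ to reduce into $\FF_5$, which
excludes the forms involving $\sqrt{17}$. Among the rest, it holds only for
$k=6$ and $a_2(h)=\pm3\sqrt6$. For these two forms
$$
a_7(h)=167,\qquad a_{11}(h)=-104\,a_2(h).
$$
These values may also be read from the identity
\begin{multline*}
\sum_{n\equiv1\ (3)}a_n(h)q^n
=\eta(3\tau)^2\eta(9\tau)^2\Big(\sum_{r,s\in\ZZ}q^{3(r^2+rs+s^2)}\Big)^4\\
=q+22q^4+167q^7+432q^{10}-235q^{13}-1244q^{16}+1361q^{19}-5616q^{22}+\cdots.
\end{multline*}
We conclude by noting that $167^2-2\cdot7^5\equiv0$ and
$104^2\cdot54\equiv4\pmod5$.
\end{proof}

%-------------------------------------------
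\section{The case $x$ odd}
%-------------------------------------------

Our aim is to show that, when $x$ is odd, the curve $E'$ is 288a1. Take
$$
A=y^2,\qquad B=x,\qquad C=z^p,\qquad J=J_{A,B},
$$
so that $F_{A,B}=F$. Fix a prime $\fp\mid p$ of $\OO$. By
Lemma~\ref{lem:reduction}, at each prime not dividing $15$, either $J$ has
good reduction or it has toric reduction with monodromy pairing divisible by
$p$. It follows from \cite[Expos\'e IX]{SGA} that $\brho_{J,\fp}$ is
unramified outside $15p$ and finite flat at the primes above $p$.

\subsection{Modularity}
We use the following lifting theorem (\cite[Theorem 1.1]{KT}, building on
\cite{Kisin}). A continuous, totally odd, almost everywhere unramified
representation $G_K\to\GL_2(\overline{\QQ}_5)$, de Rham at $\sqrt5$ with
Hodge--Tate weights $\{0,1\}$, is modular if its reduction is modular and
irreducible on $G_{K(\zeta_5)}$.

These hypotheses hold for $\rho_{J,\fr}$, by Proposition~\ref{prop:RM},
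Lemma~\ref{lem:five}, the modularity of $F$ \cite{BCDT} and quadratic base
change. So $J$ corresponds to a Hilbert newform $f$ over $K$ of parallel
weight $2$, with trivial character and level
$$
\fn\prod_{v\mid z,\ v\nmid15}v .
$$
Here $\fn$ divides $15^e$ for an absolute constant $e$, by the bounds for
conductors in \cite{BK94}.

\subsection{Irreducibility}
We claim that $\brho_{J,\fp}$ is absolutely irreducible. Note first that
$7\nmid z$. Otherwise $E$ would have multiplicative reduction at $7$, and
Proposition~\ref{prop:FNS} would give $a_7(E')\equiv\pm8\pmod p$. So $J$ has
good reduction at $7$.

Suppose that $\chi:G_K\to\overline{\FF}_p^\times$ is a constituent of
$\brho_{J,\fp}$, and put $M=\#\GL_4(\ZZ/4\ZZ)$. Over $K(J[4])$, the surface
$J$ is semistable at the primes above $15$. Thus $\chi^M$ is unramified at
all places not above $p$. By Raynaud's theorem
\cite[Corollaire 3.4.4]{Raynaud}, the restrictions of $\chi$ to the inertia
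groups above $p$ are products of fundamental characters with exponents $0$ or
$1$. Class field theory now gives $s_1,s_2\in\{0,1\}$ such that
$$
\chi^M\big((u)\big)=\tau_1(u)^{Ms_1}\tau_2(u)^{Ms_2}
$$
for all $u\in\ZZ[\varphi]$ prime to $p$, where $\tau_1,\tau_2$ are the two
homomorphisms $\ZZ[\varphi]\to\overline{\FF}_p$.

If $s_1\neq s_2$, we take $u=\varphi$ and find that $p$ divides the norm of
$\varphi^M-1$. If $s_1=s_2$, we take $u=7$. Then $p$ divides the norm of
$\pi^M-1$ or of $\pi^M-49^M$, where $\pi$ is an eigenvalue of Frobenius on
$J$ over $\FF_{49}$. These norms are nonzero and bounded, since $\pi$ has
degree at most $4$ and all its conjugates have absolute value $7$. In each
case $p$ is bounded, which proves the claim.

\subsection{Level lowering}
We first make some choices that depend neither on $p$ nor on the solution.
Embed $\OO$ in $\overline{\QQ}$, and fix a prime $\fR\mid\fr$ of
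$\overline{\QQ}$. Let $\mathcal{G}$ be the finite set of Hilbert newforms
over $K$ of parallel weight $2$, trivial character and level dividing $15^e$.
For $g\in\mathcal{G}$, put
$$
\rho_g=\psi\otimes\brho_{g,\fR}^{\,\mathrm{ss}} .
$$
This representation has determinant $\varepsilon$ and is unramified outside
$15$. If $\rho_g^\sigma\not\cong\rho_g$, then the theorems of Brauer--Nesbitt
and Chebotarev provide an effectively bounded prime $v\nmid15$ with
\begin{equation}\label{eq:separate}
\tr\rho_g(\Frob_v)\neq\tr\rho_g(\Frob_{\sigma v}).
\end{equation}
Let $T$ consist of the primes above $2$, $7$ and $11$, together with one such
pair $v,\sigma v$ for each of these $g$.

The level lowering theorems of Fujiwara, Jarvis and Rajaei
\cite{Fujiwara,Jarvis,Rajaei} (see also \cite{BCDF}) state the following. If
$p\geq7$ and $\brho_{f,\fp}$ is absolutely irreducible, then a prime $v$
exactly dividing the level can be removed from it, provided that
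$\brho_{f,\fp}$ is unramified at $v\nmid p$ or finite flat at $v\mid p$. We
obtain $g\in\mathcal{G}$ and a prime $\fP\mid\fp$ of $\overline{\QQ}$ with
$\brho_{g,\fP}\cong\brho_{J,\fp}$. For $v\in T$, this gives
$$
a_v(g)\equiv
\begin{cases}
\pm(Nv+1)\pmod{\fP} & \text{if } v\mid z,\\
a_v(f)\pmod{\fP} & \text{if } v\nmid z.
\end{cases}
$$
In the second case, $a_v(f)\in\OO$ satisfies the Weil bound in both
embeddings. So both sides range over a fixed finite set of algebraic
integers, and for large $p$ the congruence is an equality. Since
$|a_v(g)|\leq2\sqrt{Nv}$ by \cite{Blasius}, the first case cannot occur.

Thus no prime of $T$ divides $z$. By Proposition~\ref{prop:RM}, the
representation $\brho_{F,5}$ is unramified at these primes, and
\begin{equation}\label{eq:traces}
\tr\rho_g(\Frob_v)=\tr\brho_{F,5}(\Frob_v)\qquad\text{for all } v\in T .
\end{equation}

\subsection{Descent to $\QQ$}
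We check the three hypotheses of Proposition~\ref{prop:mod5} for $\rho_g$.

First, $F$ is defined over $\QQ$, so the right-hand side of
\eqref{eq:traces} takes the same value at $v$ and $\sigma v$. In view of
\eqref{eq:separate}, we have $\rho_g^\sigma\cong\rho_g$.

Second, by local-global compatibility \cite{Carayol,Taylor}, the Swan
conductor at $3$ of the $\lambda$-adic representation of a Hilbert newform
does not depend on $\lambda\nmid3$. Applying this to $g$ and to $f$, and
using \eqref{eq:swan}, we get
$$
\Sw\rho_g=\Sw\brho_{g,\fP}=\Sw\brho_{J,\fp}=\Sw\brho_{J,\fr}
=\Sw F[5]\leq1 .
$$

Third, since $x$ is odd, $yz$ is even, and so $F$ has multiplicative
reduction at $2$. The eigenvalues of $\brho_{F,5}$ at a Frobenius element of
$G_\QQ$ above $2$ are therefore $1,2$ or $-1,-2$. By \eqref{eq:traces},
$$
\tr\rho_g(\Frob_{(2)})=1^2+2^2=0 .
$$
(For the use of a prime of forced multiplicative reduction to eliminate
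newforms, compare \cite[\S3]{BK}.)

Proposition~\ref{prop:mod5} and \eqref{eq:traces} now yield
\begin{equation}\label{eq:final}
\tr\brho_{F,5}(\Frob_7^2)=0,\qquad \tr\brho_{F,5}(\Frob_{11})=\pm2 .
\end{equation}

\subsection{The primes $7$ and $11$}
Let $q\in\{7,11\}$. Since $q\nmid z$, the curve $E$ has good reduction at
$q$, and $a_q(E)=\pm a_q(E')$ because $p$ is large. If $q\mid y$, then $E$
reduces to a curve with $j=1728$, and $a_q(E)=0$ as $q\equiv3\pmod4$.

If $q\nmid y$, then $F$ also has good reduction at $q$. Its point of order
$3$ gives $a_q(F)\equiv q+1\pmod3$, so that
$$
a_7(F)\in\{-4,-1,2,5\},\qquad a_{11}(F)\in\{0,\pm3,\pm6\}.
$$
For either value of $q$, \eqref{eq:final} says that
$a_q(F)\equiv\pm2\pmod5$. Hence $a_7(F)=2$ and $a_{11}(F)=\pm3$,
respectively. By Lemma~\ref{lem:two}, $a_q(E)\equiv a_q(F)\pmod2$.

In all cases, then, $a_7(E')$ is even, and $a_{11}(E')$ is zero or odd. In
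Table~\ref{tab:curves}, the first condition leaves only 96a1 and 288a1, and
the second excludes 96a1. So $E'$ is 288a1.

%-------------------------------------------
\section{The case $4\mid x$}
%-------------------------------------------

Here $y$ and $z$ are odd. Choose $w=\pm y^5$ with $w\equiv1\pmod4$. The twist
of $E$ by one of $\pm2$ is $Y^2=X^3+12xX+16w$, and this curve has the
integral model
$$
Y^2+Y=X^3+\frac{3x}{4}X+\frac{w-1}{4},
$$
of odd discriminant $-27z^p$. Inertia at $2$ therefore acts on $E[p]$, and so
on $E'[p]$, through the scalars $\pm1$. In particular, the conductor exponent
of $E'[p]$ at $2$ is even. For large $p$, this exponent is $1$ for 54a1, and
it is $5$ for the curves of conductor $96$, $288$ and $864$. So $E'$ is 27a1.

We can now finish the proof. We have shown that $E[p]$ is a quadratic twist
of $E'[p]$, where $E'$ has CM by $\QQ(i)$ if $x$ is odd, and by
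$\QQ(\sqrt{-3})$ if $4\mid x$. The image of $\brho_{E,p}$ thus lies in the
normalizer of a Cartan subgroup, which is split precisely when $p$ splits in
the CM field. Bilu, Parent and Rebolledo \cite{BPR} proved that, for $p>13$,
an elliptic curve over $\QQ$ whose mod $p$ image lies in the normalizer of a
split Cartan subgroup has CM. Since $E$ has no CM, $p$ is inert in the CM
field. That is, $p\equiv3\pmod4$ if $x$ is odd, and $p\equiv2\pmod3$ if
$4\mid x$. This proves Theorem~\ref{thm:precise}, and with it
Theorem~\ref{thm:main}.

%-------------------------------------------
\section{Concluding remarks}
%-------------------------------------------

We have not solved $x^9+y^{10}=z^p$ for every prime $p$. The primes
$p\leq p_0$ are untouched, and a reasonable value of $p_0$ would require
computing the relevant Hilbert newforms. For large
$p\not\equiv1\pmod{12}$, what remains is to show that a non-CM elliptic curve
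over $\QQ$ cannot have the same mod $p$ representation as 27a1 or 288a1. This
is a special case both of Serre's uniformity question and of the Frey--Mazur
conjecture.

Our argument also does not reach the case $x\equiv2\pmod4$ of the equation
$x^3+y^{10}=z^p$. There $F$ has good reduction at $2$, and we lose the third
hypothesis of Proposition~\ref{prop:mod5}. The identity $(-2)^3+3^2=1$, which
corresponds to the curve 864b1, lies in this congruence class.

\end{document}
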